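\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Sing}{\mathrm{Sing}}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newenvironment{pf}{\noindent\textbf{Proof.} }{\hfill $\Box$\medskip}

\title[The Frobenius theorem on singular spaces]{Pfaffian systems and Hodge theory: the Frobenius theorem on singular spaces}
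\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Malgrange proved that an integrable Pfaffian system on a complex manifold is locally generated by exact forms if it degenerates in codimension at least three. We determine on which singular spaces this remains true. If $(X,x)$ is a normal germ which is smooth in codimension two, Malgrange's theorem holds on $(X,x)$ if and only if the first Betti number of the smooth locus of $X$ near $x$ is zero. The rank of the system is arbitrary, and no assumption is made on the depth of $X$. Along the way we prove that exactness extends across subsets of codimension three on any normal germ with vanishing first Betti number, and that formally exact systems are exact on every normal space.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In this paper we study the existence of first integrals for singular holomorphic foliations when the ambient space is itself singular. Let $\omega^1,\dots,\omega^q$ be germs of holomorphic $1$-forms on $\C^n$ satisfying the Frobenius condition. The singular Frobenius theorem of Malgrange \cite{mal1,mal2} says that, if $\omega^1\wedge\dots\wedge\omega^q$ vanishes only in codimension $\geq 3$, then there are holomorphic functions $f^1,\dots,f^q$ and an invertible holomorphic matrix $H$ such that
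$$df=H\omega .$$
We will say that such a system is \emph{exact}. The statement makes sense on any normal space which is smooth in codimension two, the forms being defined on the smooth locus, but it is not always true. The problem of finding the spaces on which it holds was taken up by Cerveau and Lins Neto \cite{cln}, and it came up again in the minimal model program for foliations \cite{ss}. As far as we know, it had been answered only for special classes of Cohen--Macaulay singularities, and only for $q=1$.

There is a reason for the first restriction. Malgrange's method begins with an infinite sequence of divisions by the forms $\omega^i$. The obstructions to these divisions lie in $H^1(X_{\reg},\OO)$, and the vanishing of this group is a condition on the depth of $X$. Our first main result shows that depth is in fact irrelevant, and that the complete answer is topological. We write $b_1(X,x)$ for the first Betti number of the smooth locus of a small neighbourhood of $x$. For an isolated singularity it is the first Betti number of the link.

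\begin{ithm}[Thm. \ref{tmain}]\label{ti1}
Let $(X,x)$ be a germ of normal complex space whose singular locus has codimension at least $3$. The following conditions are equivalent.
\begin{enumerate}
\item $b_1(X,x)=0$.
\item For every $q$, every integrable system of $q$ holomorphic $1$-forms on $X_{\reg}$ which are linearly independent outside a subset of codimension $\geq 3$ is exact at $x$.
\item The previous condition holds for $q=1$.
\end{enumerate}
\end{ithm}

Condition $(1)$ holds if $X$ is Cohen--Macaulay. It also holds for many singularities of depth two, since it holds for every cone over a projective manifold with $b_1=0$ (see \S\ref{examples}).

The implication $(1)\Rightarrow(2)$ is a case of our second main result. Here both $X$ and the system may be singular in codimension two.

\begin{ithm}[Thm. \ref{tconv} and Thm. \ref{tpure}]\label{ti2}
Let $(X,x)$ be a germ of normal complex space, and let $\omega$ be a system of $q$ holomorphic $1$-forms on $X_{\reg}$, linearly independent outside a subset of codimension $\geq 2$.
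\begin{enumerate}
\item If $\omega$ is formally exact at $x$, then it is exact at $x$.
\item If $b_1(X,x)=0$ and $\omega$ is exact at every point outside a closed analytic subset of codimension $\geq 3$, then it is exact at $x$.
\end{enumerate}
\end{ithm}

The idea behind part $(2)$ is the following. Where $\omega$ is exact, it is the restriction of a smooth foliation on the formal thickening $X\times\widehat{\C}^q$, and the choices of such a foliation form a torsor under a pro-unipotent group. We do not try to trivialize this torsor. We extend it instead to a resolution of singularities, and we show that the foliations it parametrizes acquire at worst logarithmic poles. This only uses vanishing theorems that are valid for all singularities. The hypothesis $b_1(X,x)=0$ then makes the whole structure trivial on the reduced fibre over $x$, by Hodge theory. Once it is trivial there, it can be integrated on all infinitesimal neighbourhoods of that fibre without further obstruction. This gives formal exactness, and part $(1)$ gives convergence.

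\bigskip

\textbf{Plan of the paper.} Section 1 contains the definitions and the construction of the torsor of formal thickenings. In Section 2 we extend this torsor to a resolution and prove formal exactness. Section 3 deals with convergence. In Section 4 we deduce the main theorems, construct a non-exact form whenever $b_1(X,x)\neq 0$, and give examples and applications.

\medskip

\textbf{Related works.} Cerveau and Lins Neto \cite{cln} proved Malgrange's theorem for a single form on complete intersections with small singular locus. Spicer and Svaldi \cite{ss} obtained a version for corank one foliations on isolated klt threefold singularities. For smooth $X$, part $(1)$ of Theorem \ref{ti2} is \cite[Thm. 3.1]{mal2}.

Several of our tools are borrowed. The use of Godbillon--Vey sequences, and the proof of their convergence by means of privileged neighbourhoods, are due to Malgrange, and Section 3 adapts his method. The description of a singular foliation as the restriction of a smooth one on a formal thickening is developed, for derived foliations on smooth varieties, by To\"en and Vezzosi \cite[\S 1.5]{tv}. We also use an argument of theirs in Corollary \ref{cflat}. The combination of duality and Steenbrink's vanishing theorem in Lemma \ref{lhartogs} comes from the theory of extension of differential forms \cite{svs,fl,ks}.

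\medskip

\textbf{Conventions and notations.} Throughout, $X$ is a normal complex space of pure dimension $n\geq 2$, with singular locus $\Sing(X)$. We work near a point $x\in X$, and we shrink $X$ when needed. In particular $X$ is closed in an open subset of $\C^N$. A hat denotes completion at $x$. The empty set has infinite codimension.

We write $t=(t_1,\dots,t_q)$ for formal variables and $\partial_j$ for $\partial/\partial t_j$. For a column $g$ of $q$ series in $t$, the Jacobian matrix with respect to $t$ is $\partial_t g$. On forms depending on parameters, $d_x$ is the de Rham differential with the parameters kept fixed.

\section{Pfaffian systems on normal spaces}

In this section we fix the terminology, and we describe all the ways of thickening an exact system into a smooth formal foliation.

\subsection{Reminders on differential forms}

We let $\Omega_X^{[p]}$ be the direct image on $X$ of $\Omega^p_{X_{\reg}}$. It is a coherent sheaf, and its sections extend across analytic subsets of codimension $\geq 2$. We let $\bO^p_X\subset\Omega^{[p]}_X$ be the coherent subsheaf of forms which are locally restrictions of holomorphic forms on $\C^N$. Such forms can be pulled back to any resolution of $X$. The de Rham differential of $\bO^\bullet_{X,x}$ is continuous for the adic topology, so it extends to the completion. We will often use that $\OO_{X,x}\to\widehat{\OO}_{X,x}$ is faithfully flat.

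\begin{df}\label{dpfaff}
A \emph{Pfaffian system of rank $q$} on $X$ is a column $\omega=(\omega^1,\dots,\omega^q)$ of sections of $\Omega_X^{[1]}$ such that the analytic set
$$S(\omega):=\Sing(X)\cup\{y\in X_{\reg}\ :\ (\omega^1\wedge\dots\wedge\omega^q)(y)=0\}$$
has codimension at least $2$. We say that $\omega$ is
\begin{itemize}
\item \emph{integrable} if $d\omega^i\wedge\omega^1\wedge\dots\wedge\omega^q=0$ for all $i$;
\item \emph{exact at $x$} if $df=H\omega$ for some $f\in\OO_{X,x}^q$ and $H\in GL_q(\OO_{X,x})$;
\item \emph{formally exact at $x$} if the same equality holds in the completion of $\Omega^{[1]}_{X,x}$, with $f$ and $H$ defined over $\widehat{\OO}_{X,x}$.
\end{itemize}
\end{df}

By the classical Frobenius theorem, an integrable system is exact outside $S(\omega)$. If $\omega$ is formally exact at $x$, then by faithful flatness its components belong to $\bO^1_{X,x}$ and it is integrable near $x$.

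\begin{df}
The \emph{first Betti number} of $(X,x)$ is
$$b_1(X,x):=\dim_{\C}\ \varinjlim_{V\ni x}H^1(V_{\reg},\C),$$
where $V$ runs over the open neighbourhoods of $x$.
\end{df}

By the local conic structure of analytic sets, this limit is attained on the intersection of $X$ with any small ball centred at $x$.

\subsection{Formal thickenings}\label{thick}

Let $A$ be a column of $q$ formal series in $t$ whose coefficients are $1$-forms on a space $V$. We write $A=\sum_{k\geq 0}A_k$ with $A_k$ homogeneous of degree $k$ in $t$. The forms $dt+A$ are everywhere independent on $V\times\widehat{\C}^q$, and they satisfy the Frobenius condition if and only if
\begin{equation}\label{eflat}
d_xA=\sum_j A^j\wedge\partial_jA .
\end{equation}
In this case we say that $A$ is \emph{flat}. The coefficients of a flat series are classically called a Godbillon--Vey sequence for $A_0$.

Let $\G$ be the sheaf of groups, under composition in $t$, of the columns $g\in\OO[[t]]^q$ of the form $g=t+O(t^2)$. It acts on the right on series $A$ by
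\begin{equation}\label{egauge}
A^g:=(\partial_tg)^{-1}\big(d_xg+A(g)\big),
\end{equation}
where $A(g)$ is obtained by substituting $g$ for $t$. Equivalently, $dt+A^g=(\partial_tg)^{-1}g^*(dt+A)$. This action preserves flatness and the term $A_0$.

\begin{prop}\label{ptorsor}
Let $\omega$ be a Pfaffian system which is exact at every point of an open set $U\subset X$. Let $\PP$ be the sheaf on $U$ of flat series $A$ with coefficients in $\bO_X^1$ such that $A_0=\omega$. Then $\PP$ is a $\G$-torsor.
\end{prop}

\begin{pf}
Locally we have $df=H\omega$. The series $A=\omega+H^{-1}(dH)t$ satisfies $dt+A=H^{-1}d(f+Ht)$, so it is a local section of $\PP$.

Let $k\geq 1$ and $g=t+h+O(t^{k+2})$, with $h$ homogeneous of degree $k+1$. Formula \eqref{egauge} gives
\begin{equation}\label{elead}
A^g=A-\sum_j(\partial_jh)\,\omega^j+O(t^{k+1}).
\end{equation}
As the $\omega^j$ are generically independent, the action is free.

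Suppose now that two sections $A$ and $A'$ agree in degrees $<k$, with $k\geq 1$, and put $B=A_k-A'_k$. The part of degree $k-1$ of \eqref{eflat} gives $\sum_j\omega^j\wedge\partial_jB=0$. Outside $S(\omega)$ we may locally complete $\omega$ to a basis $(\omega^l,\nu^m)$ of $1$-forms, and write $B=\sum b_l\omega^l+\sum c_m\nu^m$. We find $\partial_jc_m=0$ and $\partial_jb_l=\partial_lb_j$. Since $k\geq 1$, the $c_m$ are zero. Moreover $b_l=\partial_lh$ for a unique $h$ homogeneous of degree $k+1$. By uniqueness these local solutions glue, and by normality the coefficients of $h$ extend across $S(\omega)$. By \eqref{elead}, $A^{t+h}$ and $A'$ agree in degrees $\leq k$. We repeat this for all $k$. The resulting composition converges $t$-adically, so the action is transitive.
\end{pf}

\section{The formal theory}

In this section we prove that a system which is exact outside codimension three is formally exact at $x$, provided that $b_1(X,x)=0$.

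\subsection{Two vanishing statements}\label{van}

Let $\Sigma\subset X$ be a closed analytic subset of codimension $\geq 2$ containing $\Sing(X)$ and $x$. By Hironaka's theorem there is a projective resolution
$$\pi:Y\longrightarrow X$$
which is an isomorphism over $X\setminus\Sigma$, and such that the reduced preimages
$$E:=\pi^{-1}(\Sigma),\qquad \Phi:=\pi^{-1}(x)$$
are divisors with simple normal crossings. The fibre $\Phi$ is a projective variety and is a union of components of $E$. We will use Steenbrink's vanishing theorem \cite{st}:
\begin{equation}\label{est}
R^j\pi_*\big(\Omega_Y^p(\log E)(-E)\big)=0\qquad\text{for } p+j>n .
\end{equation}
For $p=n$ this is the Grauert--Riemenschneider theorem. In the analytic setting, \eqref{est} follows from Saito's direct image theorem for projective morphisms \cite[Thm. 2.14]{sa}. Indeed, $R\pi_*(\Omega_Y^p(\log E)(-E))[n-p]$ is a graded piece of the de Rham complex of the extension by zero of $\Q^H_{X\setminus\Sigma}[n]$, and this extension lies in perverse degrees $\leq 0$.

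\begin{lem}\label{lhartogs}
Let $Z\subset\Sigma$ be closed analytic of codimension $\geq 3$ in $X$, and let $W=\pi^{-1}(Z)$. Then
$$H^i_W(Y,\OO_Y)=0\ \text{ for } i\leq 2,\qquad H^i_W(Y,\Omega^1_Y(\log E))=0\ \text{ for } i\leq 1 .$$
\end{lem}

\begin{pf}
Let $X$ be closed in the open set $B\subset\C^N$, and let $\rho:Y\to B$ be the resulting proper map. For a vector bundle $\EE$ on $Y$ put $M=R\rho_*(\EE^\vee\otimes\Omega_Y^n)$. Relative duality \cite{rrv} gives $R\rho_*\EE\simeq R\mathcal{H}om(M,\Omega^N_B)[N-n]$. Therefore
$$R\underline{\Gamma}_Z R\rho_*\EE\simeq R\mathcal{H}om\big(M,R\underline{\Gamma}_Z\Omega_B^N\big)[N-n].$$
The codimension of $Z$ in $B$ is at least $N-n+3$. By Scheja's theorem \cite{sch}, $R\underline{\Gamma}_Z\Omega^N_B$ lies in degrees $\geq N-n+3$. Hence, if $M$ lies in degrees $\leq e$, we have $H^i_W(Y,\EE)=0$ for $i<3-e$.

By \eqref{est} we can take $e=0$ for $\EE=\OO_Y$. For $\EE=\Omega^1_Y(\log E)$ we have $\EE^\vee\otimes\Omega_Y^n=\Omega^{n-1}_Y(\log E)(-E)$, and we can take $e=1$.
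\end{pf}

The topological hypothesis enters only through the next lemma.

\begin{lem}\label{lfibre}
If $b_1(X,x)=0$, then
$$H^1(\Phi,\OO_\Phi)=0\qquad\text{and}\qquad H^0\big(\Phi,\Omega^1_Y(\log E)\otimes\OO_\Phi\big)=0 .$$
\end{lem}

\begin{pf}
Let $\nu:\widetilde{E}\to Y$ be the normalization of $E$, and let $J$ be the set of connected components of $\nu^{-1}(\Phi)$. Each $i\in J$ defines a germ of smooth divisor $E_i$ along $\Phi$.

For a neighbourhood $V$ of $x$ we have $\pi^{-1}(V)\setminus E=V\setminus\Sigma$. This space has the same $H^1$ as $V_{\reg}$, because $\Sigma$ has codimension $\geq 2$. We write the Gysin sequence of $E$ in $\pi^{-1}(V)$ and pass to the limit over $V$. This gives an exact sequence
$$0\to H^1(\Phi,\C)\to\varinjlim H^1(V_{\reg},\C)\to\C^J\xrightarrow{\ cl\ }H^2(\Phi,\C),$$
where $cl(a)=\sum a_i\,c_1(\OO(E_i))|_\Phi$. So $H^1(\Phi,\C)=0$ and $cl$ is injective.

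Let $\bO^p_\Phi$ be the quotient of $\Omega^p_Y$ by the forms whose pull-back to every component of $\Phi$ is zero. The complex $\bO^\bullet_\Phi$ resolves $\C_\Phi$, its stupid filtration induces the Hodge filtration $F$, and
$$\mathrm{Gr}^p_FH^{p+j}(\Phi,\C)=H^j(\Phi,\bO^p_\Phi)$$
(see \cite[\S 1]{fr}). In particular $H^1(\Phi,\OO_\Phi)=0$ and $H^0(\Phi,\bO^1_\Phi)=0$.

In local coordinates one sees that $\Omega^1_Y\cap\Omega^1_Y(\log E)(-\Phi)=\Omega^1_Y(\log\Phi)(-\Phi)$, and that this sheaf is the kernel of $\Omega^1_Y\to\bO^1_\Phi$. The residue sequence therefore restricts to an exact sequence
$$0\to\bO^1_\Phi\to\Omega^1_Y(\log E)\otimes\OO_\Phi\to\nu_*\OO_{\nu^{-1}(\Phi)}\to 0 .$$
The space $\nu^{-1}(\Phi)$ is reduced and compact, so its global functions form the space $\C^J$. It remains to see that the connecting map $\delta:\C^J\to H^1(\Phi,\bO^1_\Phi)$ is injective.

The map $\delta$ is computed by the logarithmic derivatives of the transition functions of the bundles $\OO(E_i)$. So $cl(a)$ lies in $F^1$, and its class in $\mathrm{Gr}^1_F$ is $\delta(a)$ up to a fixed non-zero factor. The image of $cl$ is stable under complex conjugation, hence it also lies in $\overline{F}{}^1$. If $\delta(a)=0$ we get $cl(a)\in F^2\cap\overline{F}{}^1$. This intersection is zero, because the weights of $H^2(\Phi)$ are at most $2$. Thus $cl(a)=0$, and $a=0$.
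\end{pf}

\subsection{Logarithmic extension of the thickenings}\label{logext}

Let $\omega$ be a Pfaffian system which is exact at every point of $U=X\setminus Z$, where $Z$ is closed analytic of codimension $\geq 3$. We choose a resolution as in \S\ref{van} for $\Sigma=S(\omega)\cup Z\cup\{x\}$. We put $W=\pi^{-1}(Z)$, $Y^\circ=Y\setminus W$ and $I=\OO_Y(-\Phi)$.

The torsor $\PP$ of Proposition \ref{ptorsor} induces, by pull-back and extension of the structure group, a torsor $P^\circ$ under the sheaf $\G$ of $Y^\circ$. Formula \eqref{egauge} commutes with pull-back. Hence every local section $\sigma$ of $P^\circ$ determines a flat series $A(\sigma)$ with coefficients in $\Omega^1_{Y^\circ}$, and we have
$$A(\sigma)_0=\pi^*\omega,\qquad A(\sigma g)=A(\sigma)^g .$$

\begin{prop}\label{plog}
The torsor $P^\circ$ extends to a $\G$-torsor $P$ on $Y$ which is trivial on every Stein open subset. For every local section $\sigma$ of $P$, the coefficients of $A(\sigma)$ extend across $W$ as sections of $\Omega^1_Y(\log E)$.
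\end{prop}

\begin{pf}
Let $\G_k$ be the quotient of $\G$ obtained by discarding the terms of degree $>k$, and let $P^\circ_k$ be the $\G_k$-torsor induced by $P^\circ$. The group $\G_1$ is trivial, and there are central extensions
$$0\to\OO^{r_k}\to\G_{k+1}\to\G_k\to 1 .$$
Suppose that $P_k^\circ$ has been extended to a torsor $P_k$ on $Y$. The obstruction to lifting $P_k$ to $\G_{k+1}$ lies in $H^2(Y,\OO)^{r_k}$ and vanishes on $Y^\circ$. It is zero because $H^2_W(Y,\OO)=0$. On $Y^\circ$, a given lift differs from the lift $P^\circ_{k+1}$ by an element of $H^1(Y^\circ,\OO)^{r_k}$. By the same vanishing this element comes from $Y$. So we can choose a lift $P_{k+1}$ which extends $P^\circ_{k+1}$, compatibly with the projection to $P_k$.

On a Stein open set every section of $P_k$ lifts to $P_{k+1}$. Hence $P=\varprojlim P_k$ is a $\G$-torsor which extends $P^\circ$ and is trivial on such sets.

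We now cover $Y$ by open sets $V_a$ carrying sections $\sigma_a$ of $P$. We put $A^{(a)}=A(\sigma_a)$, which is defined on $V_a\setminus W$, and $\sigma_b=\sigma_ag_{ab}$. The coefficients of $g_{ab}$ are holomorphic on the whole of $V_a\cap V_b$. We prove by induction on $k\geq 0$ that all the $A^{(a)}_k$ are logarithmic.

By \eqref{egauge}, the coefficients of $A^{(b)}_k-A^{(a)}_k$ are $\OO_Y$-linear combinations of coefficients of $d_xg_{ab}$ and of the $A^{(a)}_i$ with $i<k$. They are thus logarithmic on $V_a\cap V_b$. Consequently each coefficient of the $A^{(a)}_k$, taken modulo the logarithmic forms defined across $W$, gives a global section of $\mathcal{H}^1_W(\Omega^1_Y(\log E))$. Since $\mathcal{H}^0_W$ vanishes, the space of these sections is $H^1_W(Y,\Omega^1_Y(\log E))$. It is zero by Lemma \ref{lhartogs}, and this completes the induction.
\end{pf}

\begin{cor}\label{clog}
Assume that $b_1(X,x)=0$. There are an open cover $(V_a)$ of $Y$, flat series $A^{(a)}$ on $V_a$ with coefficients in $I\cdot\Omega^1_Y(\log E)$, and elements $g_{ab}\in\G(V_a\cap V_b)$ such that
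$$A^{(a)}_0=\pi^*\omega,\qquad A^{(b)}=(A^{(a)})^{g_{ab}},\qquad g_{ab}\equiv t \pmod I .$$
\end{cor}

\begin{pf}
As $H^1(\Phi,\OO_\Phi)=0$, every global section of $P_k|_\Phi$ lifts to $P_{k+1}|_\Phi$. So $P|_\Phi$ has a global section. On a Stein open set $V_a$ the map $\G(V_a)\to\G(V_a\cap\Phi)$ is surjective, so this section is the restriction of some $\sigma_a\in P(V_a)$. With these choices we have $g_{ab}\equiv t$ modulo $I$.

Since $d(I)\subset I\cdot\Omega^1_Y(\log E)$, formula \eqref{egauge} shows that the series $A^{(a)}=A(\sigma_a)$ agree modulo $I\cdot\Omega^1_Y(\log E)$. Their coefficients thus define global sections of $\Omega^1_Y(\log E)\otimes\OO_\Phi$. These are zero by Lemma \ref{lfibre}.
\end{pf}

\subsection{Integration along the fibre}

\begin{thm}\label{tformal}
Let $\omega$ be a Pfaffian system which is exact outside a closed analytic subset of codimension $\geq 3$. If $b_1(X,x)=0$, then $\omega$ is formally exact at $x$.
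\end{thm}

\begin{pf}
We keep the notations of \S\ref{logext}. For $m\geq 1$ we consider the complex $\K_m^\bullet=I^m\cdot\Omega^\bullet_Y(\log E)$. Let $\Delta\subset V_a$ be a polydisc centred at a point of $\Phi$, with coordinates in which $E$ is a union of coordinate hyperplanes and $\{z_1=0\}\subset\Phi$. The Lie derivative along $z_1\partial/\partial z_1$ kills the standard logarithmic frame, and it multiplies each monomial by its degree in $z_1$. It is therefore bijective on $\K_m^\bullet(\Delta)$. By Cartan's formula, $\K^\bullet_m(\Delta)$ is acyclic. Hence so is $\K^\bullet_m(\Delta)/\K^\bullet_{m+1}(\Delta)$.

Let $A=A^{(a)}$ be as in Corollary \ref{clog}. On series in $t$ with coefficients in logarithmic forms we define
$$D\beta:=d_x\beta-\sum_jA^j\wedge\partial_j\beta .$$
Flatness of $A$ means that $D^2=0$. Moreover $D-d_x$ sends $\K_m[[t]]$ into $\K_{m+1}[[t]]$.

We claim that for every $m\geq 1$ there is a column $F\in\OO(\Delta)[[t]]^q$, unique modulo $I^m$, such that
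\begin{equation}\label{eF}
F\equiv t\pmod I,\qquad DF\equiv 0\pmod{\K^1_m}.
\end{equation}
For $m=1$ we take $F=t$, for which $DF=-A$. Let $F$ be a solution for $m$. From $D^2F=0$ we get $d_x(DF)\equiv 0$ modulo $\K^2_{m+1}$. By acyclicity, applied to each coefficient in $t$, there is a $G$ with coefficients in $I^m$ such that $DF\equiv d_xG$ modulo $\K^1_{m+1}$. Then $F-G$ is a solution for $m+1$. As for uniqueness, suppose that the difference $G$ of two solutions has coefficients in $I^l$, with $1\leq l<m$. Then $d_xG\equiv 0$ modulo $\K^1_{l+1}$, so by acyclicity $G$ has coefficients in $I^{l+1}$. The claim follows.

If $F$ solves \eqref{eF} for $A^{(a)}$, then $F(g_{ab})$ solves it for $A^{(b)}$, by \eqref{egauge} and because $g_{ab}\equiv t$ modulo $I$. As $g_{ab}=t+O(t^2)$, this substitution changes neither
$$f:=F|_{t=0}\qquad\text{nor}\qquad H:=\partial_tF|_{t=0}.$$
By uniqueness, applied on small polydiscs, the entries of $f$ and $H$ are global sections of $\OO_Y/I^m$, compatible as $m$ varies. They satisfy $H\equiv\mathrm{Id}$ modulo $I$ and $df\equiv H\pi^*\omega$ modulo $\K_m^1$.

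The powers of $I$ and of $\mathfrak{m}_x\OO_Y$ are cofinal, and $\pi_*\OO_Y=\OO_X$. By Grauert's theorem on formal functions \cite[Ch. III]{bs}, we obtain $f\in\widehat{\OO}_{X,x}^q$ and $H\in GL_q(\widehat{\OO}_{X,x})$ such that $df=H\omega$ in the completion of $\pi_*\Omega^1_Y(\log E)$. This last sheaf is contained in $\Omega_X^{[1]}$, since $\Sigma$ has codimension $\geq 2$.
\end{pf}

\section{The analytic theory}

In this section $(X,x)$ is an arbitrary normal germ, and $\omega$ is a Pfaffian system which is formally exact at $x$. We construct a convergent thickening of $\omega$. We add one parameter at a time, so that all the equations to be solved involve one and the same linear map.

\subsection{Unfoldings in one parameter}

Fix a vector $e\in\C^q$. We look for a column $\omega(s)=\sum\omega_ks^k$ with $\omega_0=\omega$, and a $q\times q$ matrix $\theta(s)=\sum\theta_ks^k$, both with coefficients in $\bO^1_{X,x}$, such that
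$$d_x\omega(s)+\theta(s)\wedge\omega(s)=0,\qquad\partial_s\omega(s)=\theta(s)e .$$
The coefficients of $s^k$ in these equations are
\begin{equation}\tag{$E_k$}
\theta_k\wedge\omega_0=-d\omega_k-\sum_{i<k}\theta_i\wedge\omega_{k-i},\qquad (k+1)\,\omega_{k+1}=\theta_ke .
\end{equation}

\begin{lem}\label{lcartan}
Let $R=\widehat{\OO}_{X,x}[s]/(s^k)$, and let $\omega(s)$ be a column with entries in $\bO^1_{X,x}\otimes R$ and constant term $\omega$. The forms $\omega^j(s)$ are linearly independent over $R$. If $\xi_1,\dots,\xi_q\in\bO^1_{X,x}\otimes R$ satisfy $\sum_j\xi_j\wedge\omega^j(s)=0$, then $\xi_j=\sum_lS_{jl}\,\omega^l(s)$ for a symmetric matrix $S$ over $R$.
\end{lem}

\begin{pf}
Consider first the same statements over $\OO_{X,x}$, without the variable $s$. Outside $S(\omega)$ they are Cartan's lemma, and the matrix $S$ is unique. It extends across $S(\omega)$ by normality. The two statements express the exactness of sequences of finitely generated modules, so they persist after completion. The case of $R$ follows by filtering by the powers of $s$.
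\end{pf}

\begin{lem}\label{lunfold}
Every solution of $(E_0),\dots,(E_{k-1})$ extends to a solution of $(E_k)$. For every solution of all the $(E_k)$, there are $F\in\widehat{\OO}_{X,x}[[s]]^q$ and $H\in GL_q(\widehat{\OO}_{X,x}[[s]])$ such that
$$d_xF=H\omega(s),\qquad\partial_sF=He .$$
\end{lem}

\begin{pf}
We argue by induction on $k$, and we construct along the way the coefficients $F_0,\dots,F_{k+1}$ and $H_0,\dots,H_k$ such that
\begin{equation}\label{eind}
d_xF\equiv H\omega(s),\qquad\partial_sF\equiv He\pmod{s^{k+1}} .
\end{equation}
For $k=0$, formal exactness provides $F_0$ and $H_0$, and we set $F_1=H_0e$.

Suppose that $(E_i)$ holds for $i<k$ and that \eqref{eind} holds. Put $\theta'=H^{-1}d_xH$. Applying $d_x$ to \eqref{eind} gives
\begin{equation}\label{etheta}
d_x\omega(s)+\theta'\wedge\omega(s)\equiv 0\pmod{s^{k+1}} .
\end{equation}
Hence $(\theta-\theta')\wedge\omega(s)\equiv 0$ modulo $s^k$. By Lemma \ref{lcartan} there are polynomials $S^i_{jl}\in\widehat{\OO}_{X,x}[s]$, symmetric in $j$ and $l$, such that the matrix
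$$\theta''{}^i_j:=\theta'{}^i_j+\sum_lS^i_{jl}\,\omega^l(s)$$
is congruent to $\theta$ modulo $s^k$. By symmetry, $\theta''$ also satisfies \eqref{etheta}. So its coefficient of $s^k$ solves the first equation of $(E_k)$ over the completion. This equation is $\OO_{X,x}$-linear in $\theta_k$, and by faithful flatness it has a solution over $\OO_{X,x}$. The second equation of $(E_k)$ then defines $\omega_{k+1}$.

Now let $(\theta_k,\omega_{k+1})$ be any solution of $(E_k)$. We have $(\theta-\theta')\wedge\omega(s)\equiv 0$ modulo $s^{k+1}$. By Lemma \ref{lcartan}, the entries of $d_xH-H\theta$ are combinations of the $\omega^l(s)$ modulo $s^{k+1}$. So there is a matrix of functions $T$ with
$$(d_xH)e\equiv H\partial_s\omega(s)+T\omega(s)\pmod{s^{k+1}} .$$
Whatever the choice of $H_{k+1}$, it follows that
$$\partial_s\big(d_xF-H\omega(s)\big)\equiv(T-\partial_sH)\,\omega(s)\pmod{s^{k+1}} .$$
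The left hand side vanishes modulo $s^k$. By linear independence, $T\equiv\partial_sH$ modulo $s^k$. We choose $H_{k+1}$ so that this congruence holds modulo $s^{k+1}$, and we put $F_{k+2}=H_{k+1}e/(k+2)$. Then \eqref{eind} holds for $k+1$.
\end{pf}

\subsection{Convergence}

For a polyradius $r\in\mathbb{R}_{>0}^N$ and a convergent series $v=\sum v_\alpha z^\alpha\in\OO_N:=\OO_{\C^N,0}$, we put $\|v\|_r=\sum|v_\alpha|r^\alpha$. For forms, vectors and matrices we add the norms of all the components. We recall the theorem on privileged neighbourhoods, in the form given in the appendix of \cite{mal1} (see also \cite{ga}).

\begin{thm}[Malgrange]\label{tpriv}
Let $u:\OO_N^a\to\OO_N^b$ be $\OO_N$-linear. There is a $\C$-linear map $\lambda:\OO_N^b\to\OO_N^a$ such that $u\lambda u=u$, with the following property. There are arbitrarily small polyradii $r$ for which, with a constant $C$ depending on $r$,
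$$\|\lambda(v)\|_{\tau r}\leq C\|v\|_{\tau r}\qquad\text{for all } v \text{ and all }\tau\in[1/2,1].$$
\end{thm}

\begin{prop}\label{punfold}
For every $e\in\C^q$ there is a family $\omega(s)$, induced by $1$-forms on $\C^N$ depending holomorphically on $s\in(\C,0)$, such that $\omega(0)=\omega$ and $e\,ds+\omega(s)$ is a Pfaffian system on $X\times\C$ which is formally exact at $(x,0)$.
\end{prop}

\begin{pf}
We place $x$ at the origin of $\C^N$ and lift $\omega$ to a column $\omega_0$ of holomorphic forms on $(\C^N,0)$. Let $\kappa_1,\dots,\kappa_p$ generate the kernel of $\Omega^2_{\C^N,0}\to\bO^2_{X,x}$. We apply Theorem \ref{tpriv} to the map
$$u:(\Omega^1_{\C^N,0})^q\oplus\OO_N^p\to\Omega^2_{\C^N,0},\qquad(\xi,c)\mapsto\sum_j\xi_j\wedge\omega_0^j+\sum_lc_l\kappa_l ,$$
with $r$ so small that $\|\omega_0\|_r<\infty$.

We define forms $\theta_k$ and $\omega_{k+1}$ on $(\C^N,0)$ recursively. The $i$-th row of $\theta_k$ is the $\xi$-part of the image under $\lambda$ of the $i$-th entry of $-d\omega_k-\sum_{j<k}\theta_j\wedge\omega_{k-j}$, and $\omega_{k+1}=\theta_ke/(k+1)$. By Lemma \ref{lunfold}, these entries lie in the image of $u$ at each step. So the restrictions of our forms to $X$ solve all the $(E_k)$.

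Taking suprema over $\tau\in[1/2,1)$, we put
$$\beta_k=\sup\,(1-\tau)^k\|\omega_k\|_{\tau r},\qquad \gamma_k=\sup\,(1-\tau)^{k+1}\|\theta_k\|_{\tau r}.$$
We have the Cauchy inequality $\|d\eta\|_{\tau r}\leq C'\|\eta\|_{\tau'r}/(\tau'-\tau)$ for $\tau<\tau'\leq 1$. With $\tau'=\tau+(1-\tau)/(k+1)$ it gives
$$(1-\tau)^{k+1}\|d\omega_k\|_{\tau r}\leq 3C'(k+1)\beta_k .$$
Hence there is a constant $C''$, independent of $k$, such that
$$\gamma_k\leq C''\Big((k+1)\beta_k+\sum_{i<k}\gamma_i\beta_{k-i}\Big),\qquad \beta_{k+1}\leq\frac{C''\gamma_k}{k+1}.$$
It follows that $\gamma_0<\infty$ and that, for another constant $C_1$ and all $k\geq 1$,
$$\gamma_k\leq C_1\Big(\gamma_{k-1}+\sum_{i+j=k-1}\gamma_i\gamma_j\Big).$$
The series $\sum\gamma_ks^k$ is thus dominated by the solution $y(s)$ of $y=\gamma_0+C_1s(y+y^2)$, which converges by the implicit function theorem. Therefore $\omega(s)=\sum\omega_ks^k$ converges near the origin of $\C^N\times\C$.

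The degeneracy set of $e\,ds+\omega(s)$ meets $\{s=0\}$ inside $S(\omega)$, so it has codimension $\geq 2$ at $(x,0)$. Formal exactness is the second assertion of Lemma \ref{lunfold}.
\end{pf}

\begin{thm}\label{tconv}
On any normal germ $(X,x)$, a Pfaffian system which is formally exact at $x$ is exact at $x$.
\end{thm}

\begin{pf}
We apply Proposition \ref{punfold} $q$ times, on the normal spaces $X$, $X\times\C$, \dots, $X\times\C^{q-1}$, using in turn the vectors of the standard basis of $\C^q$. We obtain a formally exact, hence integrable, system on $X\times\C^q$. It is induced by holomorphic forms on $\C^N\times\C^q$, and along $s=0$ it equals $ds+\omega$, where now $s=(s_1,\dots,s_q)$. After multiplication by an invertible matrix it takes the form $ds+A$. Here $A$ is a column of $1$-forms on $\C^N$ depending holomorphically on $s$, and $A|_{s=0}$ induces $\omega$.

Let $\pi:Y\to X$ be a resolution as in \S\ref{van}. The system $ds+\pi^*A$ defines a smooth foliation near $\Phi\times\{0\}$ in $Y\times\C^q$, transverse to the factors $\C^q$. By the Frobenius theorem, for each $p\in\Phi$ there is a unique germ of map $F_p$ at $(p,0)$, with values in $\C^q$, such that
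$$dF_p=(\partial_sF_p)(ds+\pi^*A),\qquad F_p(p,s)=s .$$
As $\pi$ is constant on $\Phi$, the pull-back of $\pi^*A$ to each component of $\Phi$ is zero. So $F_p(p',s)=s$ for all $p'\in\Phi$ near $p$, and by uniqueness $F_{p'}$ is the germ of $F_p$ at $(p',0)$.

The germs $F_p$ therefore glue to a holomorphic map $F$ on a neighbourhood of the compact set $\Phi\times\{0\}$. By normality, $F$ descends to a neighbourhood of $(x,0)$ in $X\times\C^q$. Then $f=F|_{s=0}$ and $H=\partial_sF|_{s=0}$ satisfy $df=H\omega$ and $H(x)=\mathrm{Id}$.
\end{pf}

\section{The Frobenius theorem}

\subsection{The main theorems}

Theorems \ref{tformal} and \ref{tconv} together give the following extension theorem.

\begin{thm}\label{tpure}
Let $(X,x)$ be a normal germ with $b_1(X,x)=0$. A Pfaffian system which is exact outside a closed analytic subset of codimension $\geq 3$ is exact at $x$.
\end{thm}

We now show that the hypothesis on $b_1$ is necessary.

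\begin{prop}\label{pconverse}
Assume that $\Sing(X)$ has codimension $\geq 3$ and that $b_1(X,x)\neq 0$. Then there is an integrable Pfaffian system $\omega$ of rank one, with $S(\omega)$ of codimension $\geq 3$, which is not exact at $x$.
\end{prop}

\begin{pf}
The point $x$ is singular, so $n\geq 3$. We take $X$ Stein. We choose a cover of $X_{\reg}$ and a cocycle of constants $(c_{ab})$ whose class in $H^1(X_{\reg},\C)$ remains non-zero on every neighbourhood of $x$.

By Lemma \ref{lhartogs} with $Z=\Sigma=\Sing(X)$, we have
$$H^1(X_{\reg},\OO)=H^1(Y,\OO)=H^0(X,R^1\pi_*\OO_Y).$$
The coherent sheaf $R^1\pi_*\OO_Y$ is supported on $\Sing(X)$. After shrinking $X$, it is killed by finitely many functions whose common zero set is $\Sing(X)$. Let $h$ be a general linear combination of these functions, and let $D=\{h=0\}$. By Bertini's theorem, $dh$ has no zero on $D^\circ=D\cap X_{\reg}$. Since $h$ kills $H^1(X_{\reg},\OO)$, there are holomorphic functions $u_a$ such that
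$$u_a-u_b=h\,c_{ab} .$$

The $u_a$ define a single holomorphic function on $D^\circ$. It extends to the normalization of $D$, because $\Sing(X)$ has codimension $\geq 2$ in $D$. In particular it is bounded near $x$. We add a large constant to all the $u_a$ and shrink $X$, so that this function has no zero.

Put $\varphi_a=u_a/h$. The forms $d\varphi_a$ glue to a closed meromorphic form $d\varphi$ on $X_{\reg}$. We may replace all the $u_a$ by $u_a+h\ell$, where $\ell$ is a general linear function on $\C^N$. By Sard's theorem, the zeros of $d\varphi$ on $X_{\reg}\setminus D$ are then isolated. Consider
$$\omega:=h^2d\varphi=h\,du_a-u_a\,dh .$$
This is an integrable holomorphic $1$-form on $X_{\reg}$. It has no zero on $D^\circ$, and its other zeros are isolated. So $S(\omega)$ has codimension $\geq 3$.

Suppose that $df=H\omega$ near $x$, with $H$ a unit, and put $w=h\sqrt{H}$. Then $df=w^2d\varphi$, and differentiating gives $dw\wedge d\varphi=0$. Choose a point $p\in D^\circ$ in the connected component of $x$ in $\{w=0\}$. Near $p$ the function $w$ is a submersion, and $1/\varphi_a$ is holomorphic and constant on its fibres. So $\varphi_a=\psi(w)$ near $p$, for a function $\psi$ meromorphic on a small disc of radius $\varepsilon$.

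The points $p$ and $x$ lie in the same connected component of $\{|w|<\varepsilon\}$, and the smooth locus of this component is connected since $X$ is normal. By the identity theorem, $d\varphi=d(\psi(w))$ on a neighbourhood of $x$. There the functions $\varphi_a-\psi(w)$ are locally constant, and their differences are the $c_{ab}$. This contradicts the choice of the cocycle.
\end{pf}

\begin{thm}\label{tmain}
Let $(X,x)$ be a normal germ such that $\Sing(X)$ has codimension $\geq 3$. The following conditions are equivalent.
\begin{enumerate}
\item $b_1(X,x)=0$.
\item Every integrable Pfaffian system $\omega$ with $S(\omega)$ of codimension $\geq 3$ is exact at $x$.
\item Every such system of rank one is exact at $x$.
\end{enumerate}
\end{thm}

\begin{pf}
An integrable system is exact outside $S(\omega)$, so $(1)$ implies $(2)$ by Theorem \ref{tpure}. Clearly $(2)$ implies $(3)$, and $(3)$ implies $(1)$ by Proposition \ref{pconverse}.
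\end{pf}

\begin{rmk}
The other hypotheses cannot be dropped. The form $z_1dz_2-z_2dz_1$ shows that codimension $3$ is needed. It also matters that the foliation is defined by a Pfaffian system, that is, that its conormal sheaf is free. On the quadric cone $z_1z_2=z_3z_4$, whose link is simply connected, the level sets of $z_1/z_3$ define a foliation which is smooth outside the vertex. All its leaves accumulate at the vertex, so its holomorphic first integrals are constant.
\end{rmk}

\subsection{Examples and applications}\label{examples}

\subsubsection{Cohen--Macaulay and rational singularities.}

\begin{cor}\label{ccm}
Assume either that $X$ has rational singularities, or that $X$ is Cohen--Macaulay and $\Sing(X)$ has codimension $\geq 3$. Then a Pfaffian system which is exact outside a closed analytic subset of codimension $\geq 3$ is exact everywhere.
\end{cor}

\begin{pf}
We must show that $b_1(X,x)=0$ at each singular point $x$. We take $\Sigma=\Sing(X)$. In both cases $R^1\pi_*\OO_Y=0$. In the second case this holds because, for $X$ Stein, $H^1(Y,\OO)=H^1(X_{\reg},\OO)$ by Lemma \ref{lhartogs}, and $H^1(X_{\reg},\OO)=H^1(X,\OO)=0$ by the depth assumption (see \cite[Ch. II]{bs}).

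Take $X$ Stein and contractible. The exponential sequence shows that $H^1(Y,\Z)=0$ and that $\mathrm{Pic}(Y)$ injects into $H^2(Y,\Z)$. So a divisor supported on $E$ whose class is zero is the divisor of a meromorphic function. This function is a unit on $X_{\reg}$, hence on $X$, and the divisor is zero. The Gysin sequence now gives $H^1(X_{\reg},\C)=0$.
\end{pf}

\begin{cor}
Let $(X,x)$ be a klt germ, and let $\F$ be a foliation of codimension one with $K_\F$ $\Q$-Cartier. Assume that, outside a closed analytic subset of codimension $\geq 3$, the pair $(X,\F)$ is locally the quotient of a smooth foliation on a manifold by a finite group acting freely in codimension one. Then $\F$ has a non-constant holomorphic first integral at $x$.
\end{cor}

\begin{pf}
The conormal sheaf of $\F$ has finite order in the class group. Its index one cover $(X',x')$ is klt, so it has rational singularities, and on $X'$ the foliation is given by a Pfaffian system $\omega$ of rank one. Outside codimension $3$, $X'$ is locally $(\C^n,0)/G$, and $\omega$ lifts to an invariant integrable form without zeros. On $(\C^n,0)$ we have $df=H\omega$ with $H(0)=1$. Averaging $f$ and $H$ over $G$ shows that $\omega$ is exact on the quotient. By Corollary \ref{ccm}, $\omega$ is exact at $x'$. We take a first integral vanishing at $x'$, and its norm is the required function on $X$.
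\end{pf}

\subsubsection{Cones.}

Let $V$ be a projective manifold of dimension $\geq 2$ and $L$ an ample line bundle on $V$. Let $X=\mathrm{Spec}\bigoplus_k H^0(V,L^k)$, with vertex $x$. The Gysin sequence of the circle bundle of $L$ gives $b_1(X,x)=b_1(V)$. So Malgrange's theorem holds on the cone exactly when $b_1(V)=0$.

For example, let $V\subset\mathbb{P}^2\times\mathbb{P}^1$ be a smooth surface of bidegree $(d,1)$ with $d\geq 4$, and let $L=\OO(1,1)$. The surface $V$ is rational, while
$$H^1(V,L)\simeq H^2(\mathbb{P}^2,\OO(1-d))\neq 0 .$$
The cone has depth two, and the group $H^1(X_{\reg},\OO)$ which receives the classical obstructions is non-zero. Theorem \ref{tmain} applies nevertheless.

\begin{cor}
Let $V$ be a projective manifold of dimension $\geq 2$ with $b_1(V)=0$. Let $\F$ be a foliation of codimension $q\geq 1$ on $V$ whose saturated conormal sheaf is a direct sum of powers of an ample line bundle $L$. Then the singular set of $\F$ has a component of codimension two.
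\end{cor}

\begin{pf}
The pull-back of $L$ to the punctured cone is trivial, so the pull-back of $\F$ is given by an integrable Pfaffian system $\omega$ of rank $q$. If the conclusion fails, $S(\omega)$ has codimension $\geq 3$, and Theorem \ref{tmain} gives $df=H\omega$ at the vertex. The map $f$ is constant along the generators of the cone, which all pass through the vertex. So $f$ is constant, which is absurd.
\end{pf}

\subsubsection{Flat partial connections.}

We end with the linear counterpart of Theorem \ref{tmain}. We deduce it by integrating a foliation on the total space of the bundle and taking linear parts, as in the proof of \cite[Thm. 3.2.3]{tv}.

\begin{cor}\label{cflat}
Assume that $b_1(X,x)=0$, and let $\omega$ be an integrable Pfaffian system with $S(\omega)$ of codimension $\geq 3$. Let $\theta$ be an $r\times r$ matrix with entries in $\Omega^{[1]}_{X,x}$ such that
$$(d\theta+\theta\wedge\theta)\wedge\omega^1\wedge\dots\wedge\omega^q=0 .$$
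Then there is a matrix $M\in GL_r(\OO_{X,x})$ such that the entries of $dM-M\theta$ are $\OO_{X,x}$-linear combinations of the $\omega^i$. In other words, the connection $d+\theta$ is trivial along the leaves near $x$.
\end{cor}

\begin{pf}
On $X\times\C^r$, with coordinates $y$ on the second factor, the system $(\omega,\ dy+\theta y)$ is integrable, and its degeneracy set is $S(\omega)\times\C^r$. By Theorem \ref{tmain} at the point $(x,0)$, we have
$$dF=H_1\omega+H_2(dy+\theta y)$$
for a column $F$ of $q+r$ functions and an invertible matrix $(H_1,H_2)$. Thus $H_2=\partial_yF$ has rank $r$, and $d_xF=H_1\omega+H_2\theta y$. We differentiate this last equality with respect to $y$ at $y=0$. The matrix $M'=H_2|_{y=0}$ then satisfies $dM'\equiv M'\theta$ modulo the $\omega^i$. It remains to select $r$ rows of $M'$ which are independent at $x$.
\end{pf}

\end{document}
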